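\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\rr{\mathbb{R}}\def\SS{\mathbb{S}^{2}}
\def\i{{\rm i}}\def\e{{\rm e}}\def\p{\partial}
\def\Re{{\rm Re}\,}\def\Im{{\rm Im}\,}
\def\cA{\mathcal{A}}\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}\def\cJ{\mathcal{J}}\def\cR{\mathcal{R}}\def\cT{\mathcal{T}}
\def\MII{\mathcal{M}_{\rm II}}\def\coinf{C_{0}^{\infty}}

\begin{document}
\title[Hadamard states and Cauchy horizons]{Non-extendibility of Hadamard states\\ across the Cauchy horizon of a black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

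\begin{abstract}
We study a quantized Klein-Gordon field inside a subextremal Kerr-Newman black hole, with cosmological constant of any sign. We prove that a state which is Hadamard at the event horizon cannot be Hadamard at any point of the Cauchy horizon. This holds for all parameters of the black hole, all masses of the field and all states, with no assumption on the exterior region. The proof combines an uncertainty relation between the two horizons with a complex WKB analysis of the interior reflection coefficient. For the massless field on Kerr spacetime we also obtain an exact formula for the axisymmetric spectrum of the Unruh state at the Cauchy horizon. We deduce that its renormalized stress-energy tensor blows up like $(r-r_{-})^{-2}$ near the axis, for all spins outside a discrete set.
\end{abstract}
\maketitle

\section{Introduction \& summary of results}

\subsection{Introduction}
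The globally hyperbolic part of a rotating or charged black hole ends at a \emph{Cauchy horizon}. The metric extends smoothly across it, but the extension is no longer determined by the initial data. Penrose's \emph{strong cosmic censorship} conjecture asserts that generic perturbations make this horizon singular. For classical fields the word `generic' cannot be removed, and for some charged de Sitter black holes even generic smooth perturbations appear to be too weak \cite{CCDHJ}. Quantum fluctuations cannot be switched off, so one may hope that quantum fields are singular there in \emph{every} admissible state. The main purpose of this paper is to prove this.

\subsubsection{Hadamard states on black hole spacetimes}
Let $P=-\Box_{g}+\mu$, $\mu\in\rr$, and let $\phi$ be the associated real quantum field on a globally hyperbolic spacetime. The admissible states are the \emph{Hadamard states} \cite{KW,R}. Their two-point functions $\omega_{2}(X,X')=\omega(\phi(X)\phi(X'))$ all have the same singularities, and subtracting these defines the renormalized stress-energy tensor $\omega(T_{ab})$.

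G\'erard, Oulghazi and Wrochna \cite{GOW} constructed large families of pure Hadamard states on spacetimes of bounded geometry. Their examples include the Kerr-Kruskal spacetime, whose future boundary contains the Cauchy horizon. The physically distinguished \emph{Unruh state} is now known to be Hadamard on several black hole backgrounds \cite{DMP,HWZ,Kl,GHW}. For the massless scalar field on Kerr this was proved by H\"afner and Klein \cite{HaK}. All these states are defined up to the Cauchy horizon, and the question is whether any of them survives there.

\subsubsection{Quantum fields at Cauchy horizons}
Kay, Radzikowski and Wald \cite{KRW} proved that no Hadamard state extends across a \emph{compactly generated} Cauchy horizon. Their argument uses recurrent null geodesics and does not apply to black holes. No argument based only on the causal structure can apply, since two-dimensional massless models admit regular states, and the expected divergence is absent for the BTZ black hole \cite{DRS}.

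Early evidence for a divergence in four dimensions came from two-dimensional models \cite{BD} and from conservation laws for stationary states \cite{Hi}. On Reissner-Nordstr\"om-de Sitter spacetime, Hollands, Wald and Zahn \cite{HWZ} showed that the energy flux has a leading term $C(r-r_{-})^{-2}$ with $C$ independent of the state. Hintz and Klein \cite{HiK} extended the state independence to all subextremal parameters, and to Kerr-de Sitter spacetimes with a spectral gap. In these works the fact that $C\neq0$ rests on numerical evaluation of a mode sum, see also \cite{KSCH}. In the asymptotically flat case the evidence consists of numerical computations and near-extremal expansions for particular states \cite{ZLO,ZO,ZCOO1,Mc,AZCO,CPT}. Closest in spirit to our approach is the smoothness test of Papadodimas, Raju and Shrivastava \cite{PRS}, which compares the correlations of a given stationary state with the thermal ones required at a regular horizon.

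\subsection{Content of the paper}
We consider the Kerr-Newman metrics with cosmological constant $\Lambda\in\rr$, recalled in Sect.~\ref{s2}. They are determined by
\[
\Delta(r)=(r^{2}+a^{2})\big(1-\tfrac{\Lambda}{3}r^{2}\big)-2Mr+Q^{2},\qquad \Xi=1+\tfrac{\Lambda}{3}a^{2}.
\]
\begin{hypothesis}\label{hyp}
One has $M>0$, $\Xi>0$ and $a^{2}+Q^{2}>0$. The polynomial $\Delta$ has two simple positive zeros if $\Lambda\leq0$, and three if $\Lambda>0$. The two smallest are denoted by $r_{-}<r_{+}$.
\end{hypothesis}
This is the full subextremal range. The interior $\MII=\{r_{-}<r<r_{+}\}$ is globally hyperbolic. We denote by $\cH_{+}$ the future event horizon, and by $\cH_{-}$ the component of the Cauchy horizon which issues from the same timelike infinity. A \emph{section} of $\cH_{+}$ is a sphere of constant advanced time. We use a condition which is much weaker than the existence of a Hadamard extension.

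\begin{definition}\label{defreg}
Let $\omega$ be a state on $\MII$ whose two-point function is a distribution, and let $K\subset\cH_{\pm}$ be compact. We say that $\omega$ is \emph{regular at $K$} if there are a globally hyperbolic neighborhood $O$ of $K$ in the analytic extension and a Hadamard state $\omega'$ on $O$, such that $\omega_{2}-\omega'_{2}$ coincides on $(O\cap\MII)^{2}$ with a continuous function on $O^{2}$.
\end{definition}

\begin{theorem}\label{thmA}
Assume Hypothesis \ref{hyp} and let $\mu\in\rr$. A state on $\MII$ which is regular at a section of the event horizon $\cH_{+}$ is not regular at any point of the Cauchy horizon $\cH_{-}$.

In particular, no Hadamard state on the union of the exterior region, the event horizon and the interior has a Hadamard extension across any point of $\cH_{-}$.
\end{theorem}

The state need not be pure, quasi-free or stationary. The exterior region plays no role, so there is no assumption of mode stability, no restriction on incoming radiation, and no boundary condition when $\Lambda<0$. The scalar curvature is constant, so all curvature couplings are covered. On the Kerr-Kruskal spacetime the theorem applies, by symmetry, to both components of the Cauchy horizon and to all the states of \cite{GOW}. The state even fails to be locally normal at $\cH_{-}$, see Remark \ref{remnormal}.

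The proof has two parts. In Sect.~\ref{s3} we show that regularity at both horizons, combined with the Heisenberg uncertainty relation, bounds the reflection coefficient for \emph{classical} waves in $\MII$. In Sect.~\ref{s4} we show that every black hole satisfying Hypothesis \ref{hyp} violates this bound at high frequency.

Thm.~\ref{thmA} concerns the two-point function, and cancellations could still occur in the mean energy flux. Sects.~\ref{s5} and \ref{s6} treat this question for the Unruh state $\omega_{\rm U}$ of the massless minimally coupled field on Kerr. For the axisymmetric mode with frequency $\sigma>0$ and index $\ell$, let $\Gamma_{\ell}(\sigma)$ be the greybody factor, $B_{\ell}(\sigma)$ the squared modulus of the interior reflection coefficient, and $w_{\ell}(\sigma)$ the squared value at the pole of the normalized spheroidal harmonic. Let $\kappa_{-}$ be the surface gravity of $\cH_{-}$. Let $L$ be the principal null vector field transverse to $\cH_{-}$, normalized by $Lr=1$.

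\begin{theorem}\label{thmB}
Let $\Lambda=Q=\mu=0$ and $0<|a|<M$.
\begin{enumerate}
\item The function $(r-r_{-})^{2}\,\omega_{\rm U}(T_{ab})L^{a}L^{b}$ converges uniformly, as $r\to r_{-}$, to a continuous function $C(\theta)$ of the latitude.
\item On the axis $C(0)=\kappa_{-}^{-2}(r_{-}^{2}+a^{2})^{-1}\cF$, where
\begin{equation}\label{flux}
\cF=\frac{1}{2\pi}\sum_{\ell=0}^{\infty}\int_{0}^{\infty}\sigma\,\Gamma_{\ell}(\sigma)\Big(B_{\ell}(\sigma)-\frac{1}{\e^{2\pi\sigma/\kappa_{-}}-1}\Big)w_{\ell}(\sigma)\,d\sigma .
\end{equation}
\item $M^{2}\cF$ is a real analytic function of $|a|/M\in\,]0,1[$, and it is strictly negative for $|a|/M$ close to $1$.
\end{enumerate}
Hence, for $|a|/M$ outside a set which can accumulate only at $0$, the stress-energy tensor blows up like $(r-r_{-})^{-2}$ on an open part of the Cauchy horizon, and is not locally integrable there.
\end{theorem}

\subsection{Discussion}
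The mode sums used in the literature involve the temperature of the event horizon and an interference term between exterior and interior scattering. Both are absent from \eqref{flux}. This is due to an exact identity, Prop.~\ref{exact}, which appears to be new. Its proof continues solutions of the radial equation around the horizons in the complex plane, a technique familiar from \cite{MN,CLMR}.

Numerically the flux on the axis changes sign as the spin varies \cite{ZCOO1,Mc}, so $\cF$ is expected to have zeros. We do not prove that $C(\theta)\not\equiv0$ at those spins, although Thm.~\ref{thmA} applies to them. All our results are on a fixed background, and back-reaction is not addressed.

\subsection{Notation}
- $(\cdot|\cdot)$ is the scalar product of $L^{2}(\SS,ds)$, $ds=\sin\theta d\theta d\varphi$. It is antilinear in the first argument.

- for $f\in\coinf(\rr\times\SS)$ we set $\hat f(\tau)=\int\e^{\i\tau y}f(y,\cdot)dy\in L^{2}(\SS)$.

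- $\langle x\rangle=(1+x^{2})^{1/2}$, and $c,C$ are positive constants which may change from line to line.

\section{The Klein-Gordon equation in the black hole interior}\label{s2}

\subsection{Geometry}
Set $\rho^{2}=r^{2}+a^{2}\cos^{2}\theta$ and $\Delta_{\theta}=1+\frac{\Lambda}{3}a^{2}\cos^{2}\theta$. The metric on $\MII=\rr_{t}\times\,]r_{-},r_{+}[\,\times\SS$ is
\[
g=\rho^{2}\Big(\frac{dr^{2}}{\Delta}+\frac{d\theta^{2}}{\Delta_{\theta}}\Big)+\frac{\Delta_{\theta}\sin^{2}\theta}{\Xi^{2}\rho^{2}}\big(adt-(r^{2}+a^{2})d\varphi\big)^{2}-\frac{\Delta}{\Xi^{2}\rho^{2}}\big(dt-a\sin^{2}\theta d\varphi\big)^{2}.
\]
We introduce
\[
p=\Xi(r^{2}+a^{2}),\quad \Omega=\frac{a}{r^{2}+a^{2}},\quad \frac{dx}{dr}=\frac{p}{\Delta},\quad \kappa_{\pm}=\frac{|\Delta'(r_{\pm})|}{2p(r_{\pm})},\quad\Omega_{\pm}=\Omega(r_{\pm}).
\]
The function $x$ is a Cauchy time function. It increases to the future, from $-\infty$ at $r_{+}$ to $+\infty$ at $r_{-}$, and $|dt/dx|$ is bounded along causal curves. Set
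\[
y_{\pm}=x\mp t,\qquad s_{\pm}=(\theta,\varphi-\Omega_{\pm}t),\qquad U_{\pm}=\pm\e^{\pm\kappa_{\pm}y_{\pm}}.
\]
In the coordinates $(U_{\pm},y_{\mp},s_{\pm})$ the metric extends analytically across $\cH_{\pm}=\{U_{\pm}=0\}$. This is a Killing horizon for $K_{\pm}=\p_{t}+\Omega_{\pm}\p_{\varphi}$. Its generators are the curves $s_{\pm}={\rm const}$, its area element is $\Xi^{-1}(r_{\pm}^{2}+a^{2})ds$, and $U_{\pm}$ increases to the future across it. The derivative $\p_{y_{\pm}}=\frac12(\p_{x}\mp K_{\pm})$ is always taken at fixed $(y_{\mp},s_{\pm})$.

\subsection{Separation of variables}
Let $\psi=\Xi^{-1}p^{1/2}\phi$. The equation $P\phi=0$ becomes
\begin{equation}\label{KG}
\p_{x}^{2}\psi-(\p_{t}+\Omega\p_{\varphi})^{2}\psi-V_{0}(\cA+q_{0})\psi=0,
\end{equation}
where $V_{0}=\Delta/p^{2}$, the function $q_{0}=\mu r^{2}+p^{1/2}\p_{r}(\Delta p^{-1}\p_{r}p^{1/2})$ is smooth on $[r_{-},r_{+}]$, and
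\[
\cA=-\frac{1}{\sin\theta}\p_{\theta}\Delta_{\theta}\sin\theta\,\p_{\theta}-\frac{\Xi^{2}}{\Delta_{\theta}\sin^{2}\theta}(a\sin^{2}\theta\,\p_{t}+\p_{\varphi})^{2}+\mu a^{2}\cos^{2}\theta .
\]
The fields $\psi,\p_{x}\psi$ on $\{x={\rm const}\}$ are canonically conjugate for the measure $dtds$.

Replacing $\p_{t}$ by $-\i\sigma$ turns $\cA$ into a selfadjoint elliptic operator $\cA(\sigma)$ on $\SS$. It has an orthonormal basis of eigenfunctions $Y_{\ell m}(\sigma)$, proportional to $\e^{\i m\varphi}$, with eigenvalues $\lambda_{\ell m}(\sigma)$. For fixed $m$ the eigenvalues are simple, and each eigenfunction is even or odd under $\theta\mapsto\pi-\theta$. The function $\e^{-\i\sigma t}Y_{\ell m}u(x)$ solves \eqref{KG} iff
\begin{equation}\label{ode}
u''+qu=0,\qquad q=(\sigma-m\Omega)^{2}-V_{0}(\lambda+q_{0}),
\end{equation}
with $\lambda=\lambda_{\ell m}(\sigma)$. For $R=p^{-1/2}u$ this reads
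\begin{equation}\label{radial}
\p_{r}\Delta\p_{r}R+\Big(\frac{p^{2}(\sigma-m\Omega)^{2}}{\Delta}-\lambda-\mu r^{2}\Big)R=0 .
\end{equation}
The only finite singular points of \eqref{radial} are the zeros of $\Delta$.

Let $\sigma_{\pm}=\sigma-m\Omega_{\pm}$. We denote by $u_{\pm}$ the solutions of \eqref{ode} asymptotic to $\e^{\pm\i\sigma_{+}x}$ as $x\to-\infty$, and by $v_{\pm}$ those asymptotic to $\e^{\pm\i\sigma_{-}x}$ as $x\to+\infty$. They correspond to the Frobenius solutions at $r_{+}$ and $r_{-}$. For $\sigma_{-}\neq0$ we write
\begin{equation}\label{scat}
u_{-}=\cT v_{-}+\cR v_{+},\qquad u_{+}=\bar\cR v_{-}+\bar\cT v_{+}.
\end{equation}
Taking Wronskians shows that $\sigma_{-}\cR$ is continuous in $(\sigma,\lambda)$ and that $|\cT|^{2}-|\cR|^{2}=\sigma_{+}/\sigma_{-}$. If $\sigma_{\pm}>0$ we set
\[
\alpha=\frac{\pi\sigma_{+}}{\kappa_{+}},\qquad\beta=\frac{\pi\sigma_{-}}{\kappa_{-}},\qquad B=\frac{|\cR|^{2}}{|\cT|^{2}-|\cR|^{2}}=\frac{\sigma_{-}}{\sigma_{+}}|\cR|^{2}.
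\]
The number $B$ depends only on \eqref{radial}, and not on the choice of $x$.

A positive turn around $r_{+}$ multiplies $u_{\pm}$ by $\e^{\mp\alpha}$, and a positive turn around $r_{-}$ multiplies $v_{\pm}$ by $\e^{\pm\beta}$. By \eqref{scat}, the monodromy $\mathsf{M}$ of \eqref{radial} around both points satisfies
\begin{equation}\label{trace}
\tfrac12{\rm tr}\,\mathsf{M}=\cosh(\alpha-\beta)-2B\sinh\alpha\sinh\beta .
\end{equation}

\begin{lemma}\label{poly}
Let $\lambda=\lambda_{\ell m}(\sigma)$ and $N=2+|\sigma|+|m|+|\lambda|^{1/2}$. There is $n$ such that every solution of \eqref{ode} with $|u(0)|+|u'(0)|\leq1$ satisfies
\[
\langle x\rangle^{-1}|u(x)|+|u'(x)|+|\sigma_{\pm}u(x)|\leq CN^{n},\qquad \mp x\geq0 .
\]
\end{lemma}
\begin{proof}
For a fixed $C_{0}$ we have $\lambda+C_{0}\geq1+c\|(a\sigma\sin^{2}\theta-m)Y_{\ell m}\|^{2}$. Moreover
\[
m(1-a\Omega\sin^{2}\theta)=a\sin^{2}\theta\,(\sigma-m\Omega)-(a\sigma\sin^{2}\theta-m),
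\]
and $1-a\Omega\geq c$. Hence $|m|\leq C(|\sigma-m\Omega|+(\lambda+C_{0})^{1/2})$.

Let $q_{1}=(\sigma-m\Omega)^{2}+|V_{0}|(\lambda+C_{0})$. Since $\p_{x}\Omega$ and $\p_{x}V_{0}$ are $O(|V_{0}|)$, we get $|q_{1}'|\leq Cq_{1}$ and $|q-q_{1}|\leq Cq_{1}^{1/2}$. The energy $|u'|^{2}+q_{1}|u|^{2}$ therefore grows at most like $\e^{C|x|}$. This proves the claim for $|x|\leq C_{1}\log N$. For $C_{1}$ large, the integral of $\langle x\rangle|q-\sigma_{\pm}^{2}|$ over $\{\mp x\geq C_{1}\log N\}$ is at most $1$. On these half-lines the claim follows from Duhamel's formula and Gronwall's inequality.
\end{proof}

\section{An uncertainty relation between the two horizons}\label{s3}

\subsection{The scaling limit at a horizon}
Let $S_{\pm}\subset\SS$ be open, and suppose that $\omega$ is regular at $\{y_{\mp}=c_{\pm},\ s_{\pm}\in\bar S_{\pm}\}\subset\cH_{\pm}$. We fix real functions $\chi_{\pm}\in\coinf(\rr)$ of integral $1$, supported close to $c_{\pm}$. For $f\in\coinf(\rr\times S_{\pm})$ and $\xi\in\rr$ we define the smeared fields
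\[
A_{\xi}^{\pm}(f)=\int\overline{f(y_{\pm}\pm\xi,s_{\pm})}\,\chi_{\pm}(y_{\mp})\,\p_{y_{\pm}}\psi\;dy_{+}dy_{-}ds_{\pm}.
\]
They are localized in $\MII$ and approach $\cH_{\pm}$ as $\xi\to+\infty$. Let $n_{\pm}(\tau)=(\e^{2\pi\tau/\kappa_{\pm}}-1)^{-1}$.

\begin{lemma}\label{scaling}
For $A=A^{\pm}_{\xi}(f)$ one has, as $\xi\to+\infty$,
\[
\omega(AA^{*})\to\frac{1}{4\pi}\int_{\rr}\tau(1+n_{\pm}(\tau))\|\hat f(\tau)\|^{2}d\tau,\qquad
\omega(A^{*}A)\to\frac{1}{4\pi}\int_{\rr}\tau n_{\pm}(\tau)\|\hat f(\tau)\|^{2}d\tau .
\]
\end{lemma}
\begin{proof}
We use the following result of Moretti and Pinamonti \cite[Sect.~3]{MP}, which builds on \cite{KW}. Let $\omega'$ be Hadamard near a point of a non-degenerate Killing horizon $\{U=0\}$. Take adapted coordinates $(U,y,s)$, in which $U$ is a Kruskal coordinate increasing to the future and $s$ labels the generators. Then, as distributions near that point,
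\begin{equation}\label{KWlim}
\lim_{\epsilon\to0^{+}}\p_{U}\p_{U'}\big[\omega'_{2}(\epsilon U,y,s;\epsilon U',y',s')\big]=-\frac{1}{4\pi}\frac{\delta(s,s')}{(U-U'-\i0)^{2}},
\end{equation}
where $\delta$ refers to the area element of the horizon.

The limit is not affected if the coordinates or the volume density are changed by terms of relative size $O(U)$. Indeed this changes the test functions by $\epsilon F_{\epsilon}$, where $F_{\epsilon}=\epsilon^{-1}F(U/\epsilon,y,s)$ and $F$ stays in a bounded set of $\coinf$. Since $F_{\epsilon}-F_{2\epsilon}$ is a $U$-derivative, \eqref{KWlim} and a dyadic sum give $\omega'_{2}(\bar F_{\epsilon},F_{\epsilon})^{1/2}=O(|\log\epsilon|)$.

Points on different generators are not joined by a null geodesic, so $\omega'_{2}$ is smooth near such pairs. A continuous function contributes zero to the limit \eqref{KWlim}. By a partition of unity, \eqref{KWlim} thus holds for $\omega_{2}$ and all $s,s'\in S_{\pm}$. Passing from $\phi$ to $\psi$ replaces the area element by $ds$. In the variable $y=y_{\pm}$ the kernel $-(4\pi)^{-1}(U-U'-\i0)^{-2}$ becomes
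\[
-\frac{\kappa_{\pm}^{2}}{16\pi\sinh^{2}\big(\kappa_{\pm}(y-y'-\i0)/2\big)}=\frac{1}{4\pi}\int_{\rr}\tau(1+n_{\pm}(\tau))\e^{-\i\tau(y-y')}d\tau .
\]
This gives the first limit. The second follows from $1+n_{\pm}(-\tau)=-n_{\pm}(\tau)$.
\end{proof}

\subsection{A bound on the reflection coefficient}
The variances in Lemma \ref{scaling} do not depend on the state. Neither does the commutator of $A^{+}_{\xi}$ and $A^{-}_{\xi}$, and the key point is that it does not tend to zero.

\begin{proposition}\label{uncert}
Suppose that some state is regular at a section of $\cH_{+}$ and at a point of $\cH_{-}$. Then there is a non-empty open set $S\subset\SS$ with the following property. Let $\cI$ be a finite set of indices $(\ell,m)$, all with the same $m$ if $a\neq0$, and let $\sigma$ be such that $\sigma_{\pm}>0$. Then for all $h\in\coinf(S)$
\begin{equation}\label{bound}
\sum_{(\ell,m)\in\cI}B_{\ell m}(\sigma)\,|(Y_{\ell m}(\sigma)|h)|^{2}\leq\frac{(\e^{-\alpha}+\e^{-\beta})^{2}}{(1-\e^{-2\alpha})(1-\e^{-2\beta})}\,\|h\|^{2}.
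\end{equation}
\end{proposition}
\begin{proof}
We can use Lemma \ref{scaling} with $S_{+}=\SS$ and $S_{-}=S$ a small disc. Let $A^{\pm}=A^{\pm}_{\xi}(f_{\pm})$, where $f_{+}$ is proportional to $\e^{\i m\varphi}$ if $a\neq0$.

{\it Step 1}: we compute the limit of the commutator. By the canonical commutation relations, the kernel of $[\psi,\psi]$ is
\[
\sum_{\ell,m}\int\frac{d\sigma}{2\pi}\,\e^{-\i\sigma(t-t')}Y_{\ell m}(s)\overline{Y_{\ell m}(s')}\,E(x,x'),
\]
where $E(\cdot,x')$ is the solution of \eqref{ode} with data $(0,-\i)$ at $x'$. For $\sigma_{+}\neq0$
\[
E(x,x')=\frac{1}{2\sigma_{+}}\Big(u_{-}(x)\overline{u_{-}(x')}-u_{+}(x)\overline{u_{+}(x')}\Big).
\]
As $x\to-\infty$, the operator $\p_{y_{+}}$ annihilates $\e^{-\i\sigma t}Y_{\ell m}u_{-}$ asymptotically, and $\e^{-\i\sigma t}Y_{\ell m}u_{+}$ is asymptotic to $\e^{\i\sigma_{+}y_{+}}Y_{\ell m}(s_{+})$. As $x\to+\infty$, the $\p_{y_{-}}$ derivative of the latter mode is asymptotic to $-\i\sigma_{-}\bar\cR\,\e^{-\i\sigma_{-}y_{-}}Y_{\ell m}(s_{-})$. Hence
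\begin{equation}\label{comm}
\e^{\i(\sigma_{-}-\sigma_{+})\xi}\,[A^{-},A^{+*}]\to\frac{1}{4\pi}\sum_{\ell,m}\int\sigma_{-}\bar\cR\,\big(\hat f_{-}(\sigma_{-})|Y_{\ell m}\big)\big(Y_{\ell m}|\hat f_{+}(-\sigma_{+})\big)d\sigma .
\end{equation}
Here $\sigma_{-}-\sigma_{+}=m(\Omega_{+}-\Omega_{-})$ is the same for all contributing modes. The limit is justified by dominated convergence. Indeed, if we express $E$ through a fundamental system at $x=0$, Lemma \ref{poly} bounds the differentiated kernel by a power of $N$ for $x'\leq0\leq x$. The coefficients of the test functions decay faster than any power of $N$, uniformly in $\xi$.

{\it Step 2}: positivity of $\omega$ gives the uncertainty relation
\begin{equation}\label{CS}
|[A^{-},A^{+*}]|\leq\omega(A^{-}A^{-*})^{\frac12}\omega(A^{+}A^{+*})^{\frac12}+\omega(A^{-*}A^{-})^{\frac12}\omega(A^{+*}A^{+})^{\frac12}.
\end{equation}
Now fix $\sigma$ as in the statement. Let $h_{-}=h$, let $h_{+}$ lie in the span of the $Y_{\ell m}(\sigma)$ with $(\ell,m)\in\cI$, and take
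\[
f_{\pm}(y,s)=T^{-1/2}f_{0}(y/T)\,\e^{\pm\i\sigma_{\pm}y}h_{\pm}(s),
\]
where $f_{0}\in\coinf(\rr)$ is real, even and non-zero. In \eqref{CS} we let $\xi\to\infty$ and then $T\to\infty$. By \eqref{comm} and Lemma \ref{scaling}
\[
\Big|\sum_{\cI}\sigma_{-}\bar\cR\,(h|Y_{\ell m})(Y_{\ell m}|h_{+})\Big|\leq\sqrt{\sigma_{+}\sigma_{-}}\Big(\sqrt{(1+n_{-})n_{+}}+\sqrt{n_{-}(1+n_{+})}\Big)\|h\|\|h_{+}\|,
\]
where $n_{+}=(\e^{2\alpha}-1)^{-1}$ and $n_{-}=(\e^{2\beta}-1)^{-1}$. Taking the supremum over $\|h_{+}\|=1$ gives \eqref{bound}.
\end{proof}

\begin{remark}
If $S=\SS$, then by \eqref{trace} the bound \eqref{bound} says exactly that ${\rm tr}\,\mathsf{M}\geq-2$. This condition holds for the BTZ black hole, whose radial equation is hypergeometric with real exponents at infinity. This is consistent with \cite{DRS}.
\end{remark}

\begin{remark}\label{remnormal}
Prop.~\ref{uncert}, and hence Thm.~\ref{thmA}, remain true if `regular' means that $\omega$ is normal on the Weyl algebra of $O\cap\MII$ with respect to a quasi-free Hadamard state $\omega'$ on $O$.

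To see this, note that the one-particle vectors of the test functions in $A_{\xi}^{\pm}(f)$ are bounded. They tend weakly to zero, since $\omega'_{2}$ maps test functions to smooth functions. The corresponding Weyl operators therefore converge weakly to scalars, and their limiting expectations in $\omega$ are the Gaussians given by Lemma \ref{scaling}. Along a subnet in $\xi$ we obtain a state on the Weyl algebra of the four real fields $\Re A^{\pm},\Im A^{\pm}$, with the limiting commutators. Its restrictions to $A^{+}$ and to $A^{-}$ are Gaussian. So the four fields exist in its GNS representation and have finite variance, and \eqref{CS} holds for it.
\end{remark}

\section{Reflection at high frequency}\label{s4}

\subsection{The complex tortoise coordinate}
Let $\sigma>0$ and $m$ be such that $b^{2}=a^{2}-am/\sigma\in[0,a^{2}]$. We assume $b>0$ if $a\neq0$, and we set
\[
k=\Xi\sigma,\qquad p_{b}=r^{2}+b^{2},\qquad\frac{d\zeta}{dr}=\frac{p_{b}}{\Delta},\qquad d_{\pm}=\frac{\pi p_{b}(r_{\pm})}{|\Delta'(r_{\pm})|}.
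\]
Then $p(\sigma-m\Omega)=kp_{b}$, $\alpha=2kd_{+}$ and $\beta=2kd_{-}$. The function $u=p_{b}^{1/2}R$ solves
\begin{equation}\label{odez}
\p_{\zeta}^{2}u+(k^{2}f-V_{b})u=0,\qquad f=1-\frac{\lambda}{k^{2}}\frac{\Delta}{p_{b}^{2}},\qquad V_{b}=\frac{\mu r^{2}\Delta}{p_{b}^{2}}+p_{b}^{-1/2}\p_{\zeta}^{2}p_{b}^{1/2}.
\end{equation}
In this section we normalize $u_{\pm},v_{\pm}$ to be asymptotic to $\e^{\pm\i k\zeta}$, so that $B=|\cR|^{2}$. Near $\Re\zeta=\mp\infty$, the function $r(\zeta)-r_{\pm}$ is holomorphic in $\e^{\pm\pi\zeta/d_{\pm}}$, with a simple zero. In particular $f-1$ and $V_{b}$ decay exponentially there.

\begin{lemma}\label{strip}
One has $d_{-}<d_{+}$. Moreover there is a point $\zeta_{0}$ with $\Im\zeta_{0}=-d<0$ such that:
\begin{enumerate}
\item $r(\zeta)$ continues analytically to every point $\zeta\neq\zeta_{0}$ of the strip $\{-d\leq\Im\zeta\leq0\}$, and $p_{b}(r(\zeta))\neq0$ there;
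\item if $b>0$, then $d<d_{-}$, and near $\zeta_{0}$ the function $r-\i b$ is holomorphic in $(\zeta-\zeta_{0})^{1/2}$ with a simple zero;
\item if $b=0$, then $d=d_{-}$, and near $\zeta_{0}$ the function $r$ is holomorphic in $(\zeta-\zeta_{0})^{1/3}$ with a simple zero.
\end{enumerate}
\end{lemma}
\begin{proof}
{\it Step 1}: write $\Delta=(r-r_{-})(r-r_{+})D(r)$. Then $d_{+}-d_{-}$ has the sign of $p_{b}(r_{+})D(r_{-})-p_{b}(r_{-})D(r_{+})$. If $\Lambda\geq0$ this is positive, because $D$ is positive and non-increasing on $[r_{-},r_{+}]$. If $\Lambda<0$, comparing coefficients shows that it equals
\[
(r_{+}^{2}-r_{-}^{2})\Big(1-\tfrac{\Lambda}{3}\big(a^{2}-2b^{2}+(r_{+}+r_{-})^{2}\big)\Big)\geq(r_{+}^{2}-r_{-}^{2})\,\Xi>0 .
\]

The form $p_{b}dr/\Delta$ has no pole in the upper half-plane if $\Lambda\geq0$. It has exactly one if $\Lambda<0$, and in that case its residues sum to zero. Thus for a positively oriented simple loop in the upper half-plane
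\begin{equation}\label{loops}
\oint\frac{p_{b}}{\Delta}dr=0\qquad\text{or}\qquad\Im\oint\frac{p_{b}}{\Delta}dr=d_{-}-d_{+}<0 .
\end{equation}

{\it Step 2}: horizontal lines in the $\zeta$-plane correspond to integral curves of $p_{b}^{-1}\Delta\,\p_{r}$. This vector field is holomorphic on the Riemann sphere except at $\pm\i b$, and is tangent to the extended real axis. Let $\gamma_{y}$ be the curve corresponding to $\Im\zeta=-y$, followed from its end at $r_{-}$. For $0<y<d_{-}$ it starts in the upper half-plane. It stays there, and can be continued, unless it hits $\i b$. The curve $\gamma_{d_{-}}$ starts along the real axis to the left of $r_{-}$. If no $\gamma_{y}$ with $0\leq y\leq y_{0}\leq d_{-}$ hits $\i b$, then $r(\zeta)$ is meromorphic in a strip slightly wider than $\{-y_{0}\leq\Im\zeta\leq0\}$.

Let $b>0$, and suppose that no $\gamma_{y}$ with $y<d_{-}$ hits $\i b$. Then $r(\zeta)$ is real on the whole line $\Im\zeta=-d_{-}$. But on this line $\arg(r_{+}-r)\to-\pi d_{-}/d_{+}\in\,]-\pi,0[$ as $\Re\zeta\to-\infty$, which is a contradiction. So there is a smallest $d<d_{-}$ such that $\gamma_{d}$ hits $\i b$.

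Let $b=0$. Then $\gamma_{d_{-}}$ runs along $]0,r_{-}[$ and hits $0$. Suppose that $\gamma_{y}$ hits $0$ for some $y<d_{-}$. Closing it with the real segment and a small arc around $r_{-}$ gives a positive loop whose period has imaginary part $d_{-}-y>0$. This contradicts \eqref{loops}, so $d=d_{-}$.

In both cases let $\zeta_{0}$ be the first hitting point on $\gamma_{d}$. The behavior near $\zeta_{0}$ follows from $d\zeta/dr=p_{b}/\Delta$. Beyond $\zeta_{0}$ the edge of the strip is mapped to an integral curve in the upper half-plane. If it returned to $\i b$, it would form a loop with non-zero real period, again contradicting \eqref{loops}.
\end{proof}

\subsection{Non-rotating black holes}
The Bessel model in the next proof is the one used by Motl and Neitzke \cite{MN} for highly damped quasinormal modes.

\begin{proposition}\label{three}
If $a=0$, then $\lim_{\sigma\to+\infty}\e^{2\beta}B_{\ell m}(\sigma)=3$ for each $(\ell,m)$.
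\end{proposition}
\begin{proof}
Here $k=\sigma$ and $\lambda=\ell(\ell+1)$, and \eqref{odez} reads $u''+(\sigma^{2}-V)u=0$ with $V$ independent of $\sigma$. By Lemma \ref{strip} we have $|V|\leq C|\zeta-\zeta_{0}|^{-2}$ in the strip. Near $\zeta_{0}$ the leading term of $V$ is $r^{-1}\p_{\zeta}^{2}r\sim-\frac29(\zeta-\zeta_{0})^{-2}$.

Set $z=\sigma(\zeta-\zeta_{0})$ and restrict to the line $z\in\rr+\i$. By dominated convergence, $\sigma^{-2}V\to-\frac29z^{-2}$ in $L^{1}$ of this line. The scattering coefficients along the line therefore converge to those of $u''+(1+\frac{2}{9z^{2}})u=0$, which is solved by $z^{1/2}H^{(1,2)}_{1/6}(z)$. The solution asymptotic to $\e^{-\i z}$ at $\arg z=\pi$ is proportional to $z^{1/2}H^{(1)}_{1/6}(\e^{-\i\pi}z)$, and
\[
H^{(1)}_{\nu}(\e^{-\i\pi}z)=2\cos(\pi\nu)H^{(1)}_{\nu}(z)+\e^{-\i\pi\nu}H^{(2)}_{\nu}(z).
\]
Its coefficient of $\e^{\i z}$ at $\arg z=0$ thus has modulus $2\cos\frac{\pi}{6}=\sqrt3$. In the variable $\zeta$ this means that $|\cR\,\e^{2\i\sigma\zeta_{0}}|=|\cR|\e^{\beta}\to\sqrt3$.
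\end{proof}

\subsection{Rotating black holes}
If $b>0$ one expects $|\cR|$ to be of size $\e^{-2kd}$, which is exponentially larger than $\e^{-\beta}$. However, two turning points near $\i b$ contribute to $\cR$, and they may cancel. We show that a cancellation forces a quantization condition, using a version of Dunham's contour argument \cite{Du}.

For a polynomial $D$ with $D(\i b)\neq0$ and for $\lambda/k^{2}$ small, we set
\begin{equation}\label{period}
\begin{aligned}
\Pi_{D}(k,b,\lambda)&=-\frac12\oint\frac{(k^{2}p_{b}^{2}-\lambda D)^{1/2}}{D}\,dr\\
&=\frac{\pi\lambda}{4kb}+\frac{\lambda^{2}}{16k^{3}}\oint\frac{D}{p_{b}^{3}}dr+\frac{\lambda^{3}}{32k^{5}}\oint\frac{D^{2}}{p_{b}^{5}}dr+\cdots
\end{aligned}
\end{equation}
The integrals are over a small circle around $\i b$, and the square root is the branch close to $kp_{b}$. Note that $\Delta(\i b)\neq0$, since $\Im\Delta(\i b)=-2Mb$.

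\begin{proposition}\label{quant}
Let $0<b_{0}<|a|$. There are a neighborhood $I$ of $b_{0}$ and $\varepsilon>0$ such that, for each $C_{0}$,
\[
\exp\big(2\i\,\Pi_{\Delta}(k,b,\lambda)\big)\to-1\quad\text{as }k\to+\infty,
\]
uniformly over those $b\in I$ and $\lambda\in[0,\varepsilon k^{2}]$ for which $B\leq C_{0}\e^{-2\beta}$.
\end{proposition}
\begin{proof}
Let $\zeta_{0},d$ be given by Lemma \ref{strip} for $b=b_{0}$. We choose first $\delta>0$ small, and then $\varepsilon$ and $I$ small depending on $\delta$.

{\it Step 1}: we define paths. Consider the square with vertices $\zeta_{0}\pm\delta$, $\zeta_{0}\pm\i\delta$, parametrized by $\vartheta=\arg(\zeta-\zeta_{0})$. When $\vartheta$ increases by $4\pi$, the point $r(\zeta)$ makes one closed turn around $\i b$. The value $\vartheta=\pi/2$ is the upper vertex, seen from inside the strip.

Consider also the curve $\Im\zeta=-d-2\delta+\delta\e^{-c|\Re(\zeta-\zeta_{0})|}$, with $0<c<\pi/d_{+}$. Its left half joins $\Re\zeta=-\infty$ to the lower vertex, where $\vartheta=3\pi/2$. We continue it along the square, either to $\vartheta=\pi/2$ or to $\vartheta=5\pi/2$. Its right half joins $\Re\zeta=+\infty$ to $\vartheta=-\pi/2$. We continue it to $\vartheta=\pi/2$ or to $\vartheta=-3\pi/2$.

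By Lemma \ref{strip}, $r(\zeta)$ is analytic along these four paths, for all $b\in I$. On each of them
\[
d\,\Im\zeta\geq c_{\delta}\,\e^{-c|\Re\zeta|}|d\zeta|,\qquad|f^{1/2}-1|\leq C_{\delta}\,\varepsilon\,\e^{-c|\Re\zeta|}.
\]
Hence $\Im\int f^{1/2}d\zeta$ increases along each path.

{\it Step 2}: on a path with this property, the Liouville-Green theorem \cite[Ch.~6, Thm.~11.1]{Ol} gives the solution normalized at the starting point, with relative error $O(k^{-1})$. Let $R_{u}=p_{b}^{-1/2}u_{-}$ and $R_{v}=\cT p_{b}^{-1/2}v_{-}$, and let
\[
G(\vartheta)=p_{b}^{-1/2}f^{-1/4}\exp\Big(-\i k\int f^{1/2}d\zeta\Big)
\]
be continued along the square. We obtain constants $C_{u},C_{v}$ such that
\begin{equation}\label{LG}
\begin{aligned}
R_{u}&=C_{u}G(\vartheta)(1+O(k^{-1})),&\quad&\pi/2\leq\vartheta\leq5\pi/2,\\
R_{v}&=C_{v}G(\vartheta)(1+O(k^{-1})),&&-3\pi/2\leq\vartheta\leq\pi/2 .
\end{aligned}
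\end{equation}
Moreover $|R_{u}|\geq c\,\e^{-k(d+C_{\delta}\varepsilon)}$ at $\vartheta=\pi/2$ and at $\vartheta=5\pi/2$.

{\it Step 3}: the point $\i b$ is an ordinary point of \eqref{radial}. Hence $R_{u}$, $R_{v}$ and $R_{u}-R_{v}=\cR\,p_{b}^{-1/2}v_{+}$ are single-valued near it. Gronwall's inequality along $\Im\zeta=-d+\delta$ bounds $v_{+}$ and $k^{-1}v_{+}'$ at $\vartheta=\pi/2$ by $C\e^{k(d+C_{\delta}\varepsilon)}$. The image of the square lies in a disc of radius $O(\delta^{1/2})$ in the $r$-plane. Across this disc, solutions of \eqref{radial} grow at most by a factor $\e^{Ck\delta^{1/2}}$, with $C$ independent of $\delta$. By assumption $|\cR|\leq C\e^{-2kd_{-}}$, so in the disc
\[
|R_{u}-R_{v}|\leq C\exp\big(k(d-2d_{-}+C_{\delta}\varepsilon+C\delta^{1/2})\big).
\]
Since $d<d_{-}$, it follows that $R_{v}/R_{u}\to1$ at $\vartheta=\pi/2$. The same holds at the point of the $r$-plane given by both $\vartheta=5\pi/2$ and $\vartheta=-3\pi/2$. By \eqref{LG} we get $G(5\pi/2)/G(-3\pi/2)\to1$. One turn around $\i b$ changes the sign of $p_{b}^{-1/2}$ and preserves $f^{-1/4}$, so this ratio equals $-\e^{2\i\Pi_{\Delta}}$.
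\end{proof}

\subsection{Proof of Thm.~\ref{thmA}}
Suppose that a state is regular at a section of $\cH_{+}$ and at a point of $\cH_{-}$. Let $S$ be as in Prop.~\ref{uncert}.

Assume first that $a=0$. Fix $h\in\coinf(S)$ with $\|h\|=1$, and a finite set $\cI$ with $\sum_{\cI}|(Y_{\ell m}|h)|^{2}\geq\frac12$. Multiply \eqref{bound} by $\e^{2\beta}$ and let $\sigma\to\infty$. Since $\beta\to\infty$ and $\alpha-\beta\to\infty$, Prop.~\ref{three} gives $\frac32\leq1$, a contradiction.

Assume now that $a\neq0$. We may take $a>0$. We will show that the angular eigenvalues cannot all satisfy the quantization condition of Prop.~\ref{quant}.

{\it Step 1}: we choose the modes. The set $S$ contains a coordinate rectangle $\Theta\times\Phi$, where $\Theta$ is an open interval of latitudes whose closure avoids the poles and the equator. Choose $I=[b_{1},b_{2}]\subset\{a|\cos\theta|:\theta\in\Theta\}$, with $b_{1}<b_{2}$, and $\varepsilon$ as in Prop.~\ref{quant}. For $b\in I$ and a large integer $m$ we take $\sigma=am/(a^{2}-b^{2})$. Then $k=mk_{b}$, where $k_{b}=\Xi a/(a^{2}-b^{2})$.

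Let $\Delta_{0}=\Delta+2Mr-Q^{2}$. The substitution $r=\i a\cos\theta$ gives $\Delta_{0}=a^{2}\Delta_{\theta}\sin^{2}\theta$. It turns the eigenvalue equation for $\cA(\sigma)$ into \eqref{radial} with $\Delta_{0}$ in place of $\Delta$. This is a Sturm-Liouville problem with semiclassical parameter $1/m$. Its potential $k^{2}p_{b}^{2}/\Delta_{0}$ has two symmetric wells, at $a\cos\theta=\pm b$. For small $\lambda/k^{2}$, the action between the turning points of one well is $\Pi_{\Delta_{0}}(k,b,\lambda)$. By the Weyl law, the number of eigenvalues below $\lambda$ is $\frac{2}{\pi}\Pi_{\Delta_{0}}(k,b,\lambda)+o(m)$.

Fix a small $J>0$. Let $\lambda_{m}(b)$ be the $\lfloor2Jm/\pi\rfloor$-th eigenvalue and $Y$ the normalized eigenfunction. The functions $m^{-2}\lambda_{m}(b)$ are uniformly Lipschitz in $b$. They converge uniformly to the solution $\lambda_{J}(b)$ of
\[
\Pi_{\Delta_{0}}(k_{b},b,\lambda_{J}(b))=J,\qquad\text{so that}\qquad\lambda_{J}(b)=\tfrac{4}{\pi}k_{b}bJ+O(J^{2}).
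\]

{\it Step 2}: we apply the uncertainty relation. Outside $\Theta\cup(\pi-\Theta)$ the potential is at least $cm^{2}$, whereas $\lambda_{m}\leq CJm^{2}$. For $J$ small, at least half of the mass of $Y$ therefore lies in these two bands. By symmetry, its mass in $\Theta\times\Phi$ is at least $|\Phi|/(8\pi)$. We apply \eqref{bound} to this single mode and take the supremum over $h$. Since $\alpha>\beta\to\infty$, we obtain $B\leq C_{0}\e^{-2\beta}$ for all $b\in I$ and all large $m$.

By Prop.~\ref{quant}, the continuous function $b\mapsto\Pi_{\Delta}(mk_{b},b,\lambda_{m}(b))$ stays within $o(1)$ of $\frac{\pi}{2}+\pi\mathbb{Z}$. Hence it is constant up to $o(1)$. Dividing by $m$ and using homogeneity, we find that
\begin{equation}\label{const}
\Pi_{\Delta}(k_{b},b,\lambda_{J}(b))\ \text{ is independent of }b\in I,\text{ for all small }J>0 .
\end{equation}

{\it Step 3}: we compute this function from \eqref{period}. The contour integrals displayed there are equal to integrals over $\rr$, so odd integrands do not contribute. If $Q\neq0$ we get
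\[
\Pi_{\Delta}-J=\frac{\lambda_{J}^{2}Q^{2}}{16k_{b}^{3}}\int_{\rr}\frac{dr}{p_{b}^{3}}+O(J^{3})=c_{1}\frac{Q^{2}J^{2}}{k_{b}b^{3}}+O(J^{3}).
\]
If $Q=0$ we get
\[
\Pi_{\Delta}-J=\frac{\lambda_{J}^{3}M^{2}}{8k_{b}^{5}}\int_{\rr}\frac{r^{2}dr}{p_{b}^{5}}+O(J^{4})=c_{2}\frac{M^{2}J^{3}}{k_{b}^{2}b^{4}}+O(J^{4}).
\]
Here $c_{1},c_{2}$ are positive numerical constants. Since $k_{b}$ increases with $b$, the leading coefficient is strictly decreasing in $b$ in both cases. This contradicts \eqref{const} and proves the theorem. \qed

\section{The Unruh state at the Kerr Cauchy horizon}\label{s5}
From now on $\Lambda=Q=\mu=0$ and $0<a<M$. Only modes with $m=0$ will appear explicitly, and we drop the index $m$. Thus $\sigma_{\pm}=\sigma$, $\cA(\sigma)=-\Delta_{\SS}+a^{2}\sigma^{2}\sin^{2}\theta$ and $\alpha-\beta=4\pi M\sigma$. By the min-max principle and the Sobolev embedding
\begin{equation}\label{ang}
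0\leq\lambda_{\ell}(\sigma)-\ell(\ell+1)\leq a^{2}\sigma^{2},\qquad w_{\ell}(\sigma)\leq\|Y_{\ell}\|_{\infty}^{2}\leq C(1+\ell+|\sigma|)^{4}.
\end{equation}

\subsection{The Unruh state}
We use the coordinate
\[
x=r+\frac{1}{2\kappa_{+}}\log|r-r_{+}|-\frac{1}{2\kappa_{-}}\log|r-r_{-}|
\]
on all three components of $\rr\setminus\{r_{-},r_{+}\}$. We define $u_{\pm}$ on both sides of $r_{+}$, and $v_{\pm}$ on both sides of $r_{-}$, by the asymptotics $\e^{\pm\i\sigma x}$. In $\{r>r_{+}\}$ let $u_{\infty}$ be the solution asymptotic to $\e^{\i\sigma x}$ at infinity. The exterior scattering coefficients and the greybody factor are defined by
\[
u_{+}+\mathsf{r}u_{-}=\mathsf{t}u_{\infty},\qquad\Gamma=|\mathsf{t}|^{2}=1-|\mathsf{r}|^{2}.
\]
The Unruh state is the vacuum for affine translations along the past event horizon and along past null infinity. We quote two facts about it.

\smallskip
(U1) $\omega_{\rm U}$ is Hadamard in $\MII$ and is invariant under $\p_{t}$ and $\p_{\varphi}$, see \cite{HaK}.

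(U2) On axisymmetric test functions in $\MII$, the two-point function of $\psi$ is
\begin{equation}\label{unruh}
\sum_{\ell}\int_{\rr}\frac{d\sigma}{4\pi\sigma}\,\e^{-\i\sigma(t-t')}Y_{\ell}(s)\overline{Y_{\ell}(s')}\Big(\frac{u_{\rm up}(x)\overline{u_{\rm up}(x')}}{1-\e^{-2\alpha}}+1_{\sigma>0}\,\Gamma\,u_{-}(x)\overline{u_{-}(x')}\Big),
\end{equation}
where $u_{\rm up}=\e^{-\alpha}u_{+}+\mathsf{r}u_{-}$ and $\alpha=\pi\sigma/\kappa_{+}$ for all real $\sigma$.
\smallskip

Formula \eqref{unruh} is the definition of the state written in modes, see \cite{ZCOO2}. The factor $\e^{-\alpha}$ comes from continuing $(-U_{+})^{\i\sigma/\kappa_{+}}$ through the lower half-plane.

\subsection{An exact formula for the spectrum}
By \eqref{scat}, for $\sigma>0$ the coefficient of $v_{-}\overline{v_{-}}$ in the bracket of \eqref{unruh} is
\begin{equation}\label{defN}
1+N_{\ell}(\sigma):=\frac{|\e^{-\alpha}\bar\cR+\mathsf{r}\cT|^{2}}{1-\e^{-2\alpha}}+\Gamma|\cT|^{2}.
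\end{equation}
Since $|\cT|^{2}-|\cR|^{2}=1$, the coefficient at frequency $-\sigma$ is $-N_{\ell}(\sigma)$. So $N_{\ell}$ is the occupation number of the modes which run along $\cH_{-}$. In a regular state it would be $n_{-}(\sigma)$.

\begin{proposition}\label{exact}
For all $\ell$ and all $\sigma>0$ one has $N_{\ell}=\Gamma_{\ell}B_{\ell}+(1-\Gamma_{\ell})\,n_{-}(\sigma)$.
\end{proposition}
\begin{proof}
We continue the solution $R=p^{-1/2}\mathsf{t}u_{\infty}$ of \eqref{radial} from $\{r>r_{+}\}$ to the upper half-plane, which contains no singular point. The current $j=\sigma^{-1}\Im(\Delta\bar R\,\p_{r}R)$ of its boundary value is constant on each of the three real intervals. Passing above $r_{+}$ multiplies $\e^{\pm\i\sigma x}$ by $\e^{\mp\alpha/2}$, and passing above $r_{-}$ multiplies it by $\e^{\pm\beta/2}$.

On $]r_{-},r_{+}[$ we obtain
\[
p^{1/2}R=\e^{-\alpha/2}u_{+}+\e^{\alpha/2}\mathsf{r}u_{-}=b_{+}v_{+}+b_{-}v_{-},\qquad b_{-}=\e^{\alpha/2}(\e^{-\alpha}\bar\cR+\mathsf{r}\cT).
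\]
Computing $j$ at the two ends of this interval gives
\[
|b_{+}|^{2}-|b_{-}|^{2}=\e^{-\alpha}-\e^{\alpha}|\mathsf{r}|^{2}.
\]
Since $\sigma>0$, the solution $R$ is recessive at infinity in the upper half-plane. Its asymptotic form $\mathsf{t}\,r^{-1}\e^{\i\sigma x}$ therefore holds for $0\leq\arg r\leq\pi$, see \cite[Ch.~7, Sect.~2]{Ol}. Computing $j$ at the two ends of $]-\infty,r_{-}[$ gives
\[
\e^{\beta}|b_{+}|^{2}-\e^{-\beta}|b_{-}|^{2}=\e^{\beta-\alpha}(1-|\mathsf{r}|^{2}).
\]
Eliminating $b_{+}$ we find $|b_{-}|^{2}\sinh\beta=\e^{\beta}|\mathsf{r}|^{2}\sinh\alpha$. The first term in \eqref{defN} is $|b_{-}|^{2}/(2\sinh\alpha)$, so it equals $(1-\Gamma)(1+n_{-})$. The second term equals $\Gamma(1+B)$.
\end{proof}

\subsection{The stress-energy tensor}
We now prove statements (1) and (2) of Thm.~\ref{thmB}. As in \cite{HWZ}, we compare $\omega_{\rm U}$ with a stationary state which is Hadamard at $\cH_{-}$.

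We use the following theorem of G\'erard \cite[Thm.~1.1]{G}, due to Sanders \cite{Sa} in the static case. Consider a globally hyperbolic spacetime with a bifurcate Killing horizon, a compact connected bifurcation surface and a wedge reflection. Assume that there is a complete Cauchy surface through the bifurcation surface, and that the Killing field is time-like on the rest of this Cauchy surface, uniformly near infinity. Assume that the potential is invariant and bounded below by a positive constant. Then the double KMS state at the Hawking temperature has a unique Hadamard extension to the whole spacetime. By uniqueness, this extension is invariant under the Killing flow.

\begin{lemma}\label{ref}
For some $\delta>0$ there is a $K_{-}$-invariant state $\omega_{0}$ on $\{r_{-}<r<r_{-}+\delta\}$ which extends as a Hadamard state across $\cH_{-}$.
\end{lemma}
\begin{proof}
Take the region $\{|r-r_{-}|<\delta\}$ around the inner bifurcation sphere in Kruskal coordinates \cite[Ch.~3]{ON}. Changing the sign of both Kruskal coordinates is a wedge reflection. For $\delta$ small, $K_{-}$ is time-like and $\{t=0\}$ is space-like in the two wedges $\{r<r_{-}\}$.

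If $\Box_{g}\phi=0$, then $\phi/r$ solves the Klein-Gordon equation for the metric $r^{2}g$ with the potential $-r^{-3}\Box_{g}r=-r^{-3}\rho^{-2}\Delta'(r)$. This potential is positive near $r_{-}$. We now modify both wedges symmetrically in $\{r<r_{-}-\delta/2\}$, using the coordinates $(t,r,s_{-})$. We first cut off the shift vector, which keeps $K_{-}$ time-like. We then interpolate the lapse, the spatial metric and the potential to those of an infinite static cylinder with potential $1$.

The resulting spacetime has the same causal structure as the Kerr-Kruskal spacetime, with $\{t=0\}$ as a complete Cauchy surface. The quoted theorem applies to it. We restrict its state to the unmodified region and undo the conformal change.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thmB} (1), (2)]
Let $W$ be the difference of the two-point functions of $\psi$ in the states $\omega_{\rm U}$ and $\omega_{0}$. It is a smooth symmetric bisolution of \eqref{KG} for large $x,x'$, invariant under the flow $\tau_{t}$ of $K_{-}$. Fix a large $x_{1}$.

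{\it Step 1}: all derivatives of $W$ are bounded near $x=x'=x_{1}$, uniformly in $t,t'$.

For either state let $\Lambda^{+}(f,f')=\omega(\psi(f)^{*}\psi(f'))$ and $\Lambda^{-}(f,f')=\omega(\psi(f')\psi(f)^{*})$. These forms are positive and invariant, and $W=\Lambda^{\pm}_{\rm U}-\Lambda^{\pm}_{0}$ for both signs. By the Hadamard condition \cite{R}, their wave front sets lie over opposite halves of the light cone. Hence there are properly supported pseudodifferential operators $Q^{\pm}$ with $Q^{+}+Q^{-}=1$ such that $\Lambda^{\pm}(Q^{\pm}\cdot,Q^{\pm}\cdot)$ has a smooth kernel.

Let $f,f'$ be supported in a fixed compact set, and write $f=Q^{+}f+Q^{-}f$. By the Cauchy-Schwarz inequality and invariance, there is $n_{0}$ such that
\[
|W(f,\tau_{t}f')|\leq C_{n}\|f\|_{H^{-n}}\|f'\|_{H^{n_{0}}}\quad\text{for all }n\text{ and all }t .
\]
The same holds with the roles of $f$ and $f'$ exchanged. The localized kernel of $W(\cdot,\tau_{t}\cdot)$ therefore has a rapidly decreasing Fourier transform, uniformly in $t$.

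{\it Step 2}: we propagate to $\cH_{-}$. Let $\psi$ be a solution of \eqref{KG} whose data at $x_{1}$ are bounded with all derivatives. To estimate it near $(t_{0},x)$ we may cut off the data to $|t-t_{0}|\leq C\langle x\rangle$. Lemma \ref{poly}, with $x_{1}$ in place of $0$, and the Sobolev embedding then show that all derivatives of $\psi$ in $(t,s)$ are $O(\langle x\rangle^{3/2})$. By \eqref{KG}, $(\p_{x}-K_{-})\p_{y_{-}}\psi$ and its derivatives in $(t,s)$ are $O(\e^{-\kappa_{-}x})$. Integrating at fixed $(y_{-},s_{-})$ shows that $\p_{y_{-}}\psi$ converges as $x\to\infty$, uniformly in $(y_{-},s_{-})$.

Each of these estimates involves finitely many derivatives of the data, so we can apply them to both variables of $W$. Thus $\p_{y_{-}}\p_{y'_{-}}W$ converges uniformly to a continuous function $W_{\infty}(y_{-}-y'_{-},s_{-},s'_{-})$.

We have $L=\frac{p}{\Delta}(\p_{x}+\p_{t}+\Omega\p_{\varphi})$, so that
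\[
(r-r_{-})L=-\big(\kappa_{-}^{-1}+o(1)\big)\p_{y_{-}}+O(\e^{-2\kappa_{-}x})\p_{\varphi}.
\]
Since $L$ is null, the difference of the expectations of $T_{ab}L^{a}L^{b}$ in the two states is the restriction to the diagonal of $L\otimes L$ applied to $(p\otimes p)^{-1/2}W$. The tensor $\omega_{0}(T_{ab})$ is smooth across $\cH_{-}$. This proves (1), with
\[
C=\kappa_{-}^{-2}p(r_{-})^{-1}W_{\infty}(0,s,s).
\]
By (U1) this function depends only on $\theta$.

{\it Step 3}: we identify $W_{\infty}$. Let $f$ be axisymmetric and $A=A^{-}_{\xi}(f)$. By Step 2, $\omega_{\rm U}(AA^{*})-\omega_{0}(AA^{*})$ tends to $\int\bar f\,W_{\infty}f$. The limit of the second term is given by Lemma \ref{scaling}.

For the first term we use \eqref{unruh}. The Cauchy data of \eqref{unruh} at $x=0$ form a positive, $t$-invariant distribution, so their spectral measure is polynomially bounded. By Lemma \ref{poly} we can then pass to the limit mode by mode, and only the coefficient of $v_{-}\overline{v_{-}}$ survives. We obtain
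\[
\int\bar f\,W_{\infty}f=\frac{1}{4\pi}\sum_{\ell}\int_{\rr}|\sigma|\big(N_{\ell}(|\sigma|)-n_{-}(|\sigma|)\big)\,|(Y_{\ell}|\hat f(\sigma))|^{2}d\sigma .
\]
By Prop.~\ref{exact}, $N_{\ell}-n_{-}=\Gamma_{\ell}(B_{\ell}-n_{-})$. This decays exponentially in $(\sigma,\ell)$, by the estimate \eqref{decay} proved below. We may therefore let $f$ tend to the Dirac mass at the pole, which gives (2).
\end{proof}

\section{Non-vanishing of the flux}\label{s6}
We now prove statement (3) of Thm.~\ref{thmB}. By scaling, $M^{2}\cF$ depends only on $a/M$. We fix $a$ and vary $M\in\,]a,\infty[$, so that $\lambda_{\ell}$ and $w_{\ell}$ do not depend on the parameter. We write \eqref{ode} as $u''+(\sigma^{2}-V)u=0$ with $V=V_{0}(\lambda+q_{0})$, and we set
\[
\eta=\sigma\lambda^{-1/2},\qquad Z=1+|\sigma|+|\lambda|^{1/2}\log(2+|\eta|^{-1}),\qquad F(\sigma,\lambda,M)=\sigma\Gamma\,(B-n_{-}).
\]

The numerator $\Delta'p-4r\Delta$ of $\p_{r}V_{0}$ is a cubic. Its signs at $-\infty,r_{-},r_{+},+\infty$ alternate, so it has exactly one zero $r_{*}>r_{+}$, which is simple. The location of its other zeros gives $|\p_{r}\log V_{0}|\geq2|r-r_{*}|/p$ for $r>r_{+}$. The function $q_{0}$ is holomorphic at infinity. Hence for large $\lambda$ the exterior potential $V$ is positive and has a single critical point, a non-degenerate maximum. This is uniform as $M\to a$, because $r_{*}$ stays away from $r_{+}$.

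\subsection{Estimates for real parameters}
\begin{lemma}\label{real}
Let $\sigma>0$ and $\lambda=\lambda_{\ell}(\sigma)$. There are $\lambda_{0}>0$ and $\eta_{0}\in\,]0,1[$ such that, uniformly for $M$ in bounded subsets of $]a,\infty[$:
\begin{enumerate}
\item $B\sinh\alpha\sinh\beta\leq C\sigma^{2}\e^{C\sigma}$;
\item $\Gamma\leq\eta^{c\sqrt\lambda}$ if $\lambda\geq\lambda_{0}$ and $\eta\leq\eta_{0}$.
\end{enumerate}
Moreover, for each $\eta_{1}>0$ and uniformly for $M$ in compact subsets of $]a,\infty[$:
\begin{enumerate}\setcounter{enumi}{2}
\item $B\leq C\e^{-c\sigma}$ if $\eta\geq\eta_{1}$ and $\sigma\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We compute $\mathsf{M}$ along the ellipse $r=M+z+(M^{2}-a^{2})/(4z)$, where $z=z_{0}\e^{\i\vartheta}$ and $z_{0}$ is large. On it $dr/d\vartheta=\i\Delta^{1/2}$, and $y=\Delta^{1/4}R$ solves
\[
\p_{\vartheta}^{2}y+\big(\lambda-\sigma^{2}p^{2}/\Delta-q_{2}\big)y=0,
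\]
where $q_{2}$ is bounded and independent of $(\sigma,\lambda)$. By \eqref{ang}, the coefficient differs by $O(\sigma^{2})$ from its value at $\sigma=0$. For the norm $\big((1+\ell+\sigma)^{2}|y|^{2}+|y'|^{2}\big)^{1/2}$, the propagators of both equations are bounded by $\e^{C(1+\sigma)}$. By Duhamel's formula, ${\rm tr}\,\mathsf{M}$ differs from its value at $\sigma=0$ by at most $C\sigma^{2}\e^{C\sigma}$. At $\sigma=0$, equation \eqref{radial} is Legendre's equation and has a polynomial solution, so ${\rm tr}\,\mathsf{M}=2$. We conclude by \eqref{trace}.

(2) Let $x_{1}<x_{2}$ be the two exterior turning points. For a real solution, $e=u'^{2}+(\sigma^{2}-V)u^{2}$ satisfies $e'=-V'u^{2}$. So if the solution has amplitudes $A_{\pm}$ at $\pm\infty$, then
\[
|u'(x_{1})|\leq\sigma A_{-},\qquad|u'(x_{2})|\leq\sigma A_{+}.
\]
Let $u$ have data $(1,0)$ at $x_{1}$. Let $\tilde u$ have the same amplitude at $-\infty$, with the phase shifted by $\pi/2$. Their Wronskian gives $\sigma A_{-}^{2}=|\tilde u'(x_{1})|\leq\sigma A_{-}$, hence $A_{-}\leq1$.

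On $[x_{1},x_{2}]$ the function $u$ is convex and increasing. On a subinterval $[C,c/\eta]$ it satisfies $u''\geq c\lambda x^{-2}u$. Comparison with the Euler equation gives $u'(x_{2})\geq\eta^{-c\sqrt\lambda}$. Since $A_{+}\leq2\Gamma^{-1/2}A_{-}$, we get $\Gamma\leq4\sigma^{2}u'(x_{2})^{-2}$, which proves (2).

(3) In the interior $V_{0}<0$. The Liouville variable $z=\int(1-\eta^{-2}V_{0})^{1/2}dx$ maps a neighborhood of $\rr$ conformally onto a strip $\{|\Im z|\leq\delta\}$, with $\delta$ uniform for $\eta\geq\eta_{1}$. The equation becomes $y''+(\sigma^{2}-q_{3})y=0$, where $q_{3}$ is holomorphic and uniformly integrable on horizontal lines. Gronwall's inequality along $\Im z=-\delta$ gives $|\cR|\leq C\e^{-2\delta\sigma}$.
\end{proof}

For $\eta\leq\eta_{1}$ with $\eta_{1}$ small we combine (1) and (2). For $\eta\geq\eta_{1}$ we combine (1), (3) and $\Gamma\leq1$. We obtain, locally uniformly in $M$,
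\begin{equation}\label{decay}
|F(\sigma,\lambda,M)|\leq C\e^{-cZ}\qquad\text{if }\lambda=\lambda_{\ell}(\sigma)\geq\lambda_{0}.
\end{equation}
The remaining pairs $(\sigma,\ell)$ form a bounded set, on which $F$ is bounded by (1). In particular \eqref{flux} converges absolutely.

\subsection{The sign near extremality}
\begin{proposition}\label{sign}
One has $\cF<0$ if $M-a$ is small enough.
\end{proposition}
\begin{proof}
Since $\alpha>\beta$, Lemma \ref{real} (1) gives $B/n_{-}\leq C\sigma(\sigma+\kappa_{+})\e^{C\sigma}$. Hence there is $\sigma_{0}>0$, independent of $\ell$ and of $M$ close to $a$, such that $B\leq n_{-}/2$ for $\sigma\leq\sigma_{0}$. In this range the integrand of \eqref{flux} is non-positive for every $\ell$.

We keep only $\ell=0$ and $\sigma\in[\sigma_{0}/4,\sigma_{0}/2]$. There $w_{0}\geq c$. Also $\Gamma_{0}\geq\exp(-2\sigma^{-1}\int|V|dx)\geq c$, because $\int|V|dx=\int_{r_{+}}^{\infty}|\lambda+q_{0}|p^{-1}dr$ is bounded. So the frequencies $\sigma\leq\sigma_{0}$ contribute at most $-c\,\e^{-\pi\sigma_{0}/\kappa_{-}}$.

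By Lemma \ref{real} (2) and \eqref{ang}, $\sum_{\ell}\Gamma_{\ell}w_{\ell}$ is bounded by a polynomial in $\sigma$. So the frequencies $\sigma\geq\sigma_{0}$ contribute at most
\[
C\int_{\sigma_{0}}^{\infty}\e^{C\sigma-2\pi\sigma/\kappa_{-}}d\sigma=O\big(\e^{-2\pi\sigma_{0}/\kappa_{-}}\big).
\]
The claim follows, since $\kappa_{-}\to0$ as $M\to a$.
\end{proof}

\subsection{Analyticity}
We have $\Gamma=(\cJ(\sigma)\cJ(-\sigma))^{-1}$, where the Jost function
\[
\cJ(\sigma)=(2\i\sigma)^{-1}(u_{-}u_{\infty}'-u_{-}'u_{\infty})
\]
is holomorphic in $(\sigma,\lambda,M)$ for $\sigma$ in a narrow sector around either real half-axis. The difficulty comes from trapping. When $M$ becomes complex, zeros of $\cJ$ with large $\ell$ cross the real axis, and the contour of integration has to follow them. The three lemmas needed for this are proved in Appendix \ref{app}.

\begin{proposition}\label{analytic}
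$\cF$ is a real analytic function of $M\in\,]a,\infty[$.
\end{proposition}
\begin{proof}
Fix $M_{0}>a$. In the exterior $V_{0}<p^{-1}<a^{-2}$, so we can choose $\eta_{2}$ with $\max V_{0}<\eta_{2}^{2}<a^{-2}$ at $M=M_{0}$. For $M$ near $M_{0}$ and $|\lambda|$ large, the critical value of $V$ has the form $V_{*}=\lambda v_{*}(M,\lambda^{-1})$, with $v_{*}$ holomorphic. Let $\ell_{0}$ be large.

{\it Step 1}: we split \eqref{flux} into three parts. The first consists of $\ell<\ell_{0}$ and $\sigma\leq\sigma_{1}$, with $\sigma_{1}$ large. It is holomorphic near $M_{0}$. Indeed $\Gamma$ is bounded there by Lemma \ref{low}, and $B$ is bounded because the proof of Lemma \ref{real} (1) applies to complex $M$.

The second part consists of $\ell<\ell_{0}$, $\sigma\geq\sigma_{1}$, together with $\ell\geq\ell_{0}$, $\eta\geq\eta_{2}$. On all of it $\lambda$ is large and $\eta\geq\eta_{2}$. Hence $|\sigma^{2}/V_{*}|\geq E_{0}$ for some $E_{0}>1$ and all $M$ near $M_{0}$. Here we keep $\sigma$ real.

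The third part consists of $\ell\geq\ell_{0}$, $\eta\leq\eta_{2}$. Here we use $\eta$ as the variable of integration, as in Lemma \ref{angular}. Consider the map
\[
\eta\mapsto\tau(\eta)=\eta\,v_{*}\big(M,\hat\lambda_{\ell}(\eta)^{-1}\big)^{-1/2},\qquad\text{for which }\tau^{2}=\sigma^{2}/V_{*}.
\]
On a complex neighborhood of $[0,\eta_{2}]$ it is uniformly close to the linear map $\eta\,v_{*}(M_{0},0)^{-1/2}$. It is therefore invertible on a smaller neighborhood, with inverse holomorphic in $M$. Let $\tau_{2}=\eta_{2}v_{*}(M_{0},0)^{-1/2}>1$. We integrate over the preimage of the two segments $[0,\tau_{2}]$ and $[\tau_{2},\tau(\eta_{2})]$, each parametrized linearly. For real $M$ this path is real, and the integral is unchanged.

{\it Step 2}: in the second and third parts, fix $\ell$ and the parameter on the path. Then $F$ is a function of $M$ in a disc around $M_{0}$, whose radius does not depend on these choices. On this disc $Z$ varies by a bounded factor, and Lemma \ref{zerofree} applies.

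Thus $\log|\cJ(\sigma)\cJ(-\sigma)|$ is harmonic in $M$, is at most $CZ$, and is non-negative at $M_{0}$. Harnack's inequality gives $|\Gamma|\leq\e^{CZ}$ on the disc of half the radius. By \eqref{trace} and Gronwall's inequality on a fixed loop, $B$ and $n_{-}$ are holomorphic and bounded by $\e^{CZ}$ as well.

So $|F|\leq\e^{CZ}$ on the smaller disc, while $|F|\leq C\e^{-cZ}$ on its real diameter by \eqref{decay}. The two-constants theorem gives $|F|\leq C\e^{-cZ/2}$ on a still smaller disc, again of uniform radius. The weights in \eqref{flux} are polynomially bounded. The sums and integrals therefore converge uniformly on that disc, and define a holomorphic extension of $\cF$.
\end{proof}

Props.~\ref{sign} and \ref{analytic} complete the proof of Thm.~\ref{thmB}.

\appendix
\section{}\label{app}
We keep the notation of Sect.~\ref{s6} and fix $M_{0}>a$.

\subsection{The Jost function for large $\lambda$}
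The next proof is a complex scaling argument of the kind used for barrier top resonances in \cite{BCD}.

\begin{lemma}\label{zerofree}
Let $E_{0}>1$. There is $\delta>0$ with the following property. Suppose that $|M-M_{0}|$, $|\lambda|^{-1}$, $|\arg\lambda|$ and $|\arg\sigma|$ are at most $\delta$. Suppose also that $E=\sigma^{2}/V_{*}$ is real and positive, or satisfies $|E|\geq E_{0}$. Then $0<|\cJ(\pm\sigma)|\leq\e^{CZ}$.
\end{lemma}
\begin{proof}
By complex conjugation it suffices to treat $\cJ(\sigma)$.

{\it Step 1}: we normalize the potential. Let $\mathcal{W}=V_{0}/\max V_{0}$, taken at $M=M_{0}$. Near the closed interval $[r_{+},\infty]$ of the Riemann sphere, $V/V_{*}$ is a small holomorphic perturbation of $\mathcal{W}$. Both functions have a simple zero at the horizon, a double zero at infinity, and one non-degenerate critical point in between, with critical value $1$. There is therefore a holomorphic map $\Psi$, close to the identity, such that $V\circ\Psi=V_{*}\mathcal{W}$. It is obtained from the implicit function theorem, after taking square roots at the critical point and at infinity.

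Let $z$ be the tortoise coordinate for $M_{0}$, and let $X(z)$ be the tortoise coordinate for $M$ of the point $\Psi(r(z))$. As a function of $r$, the derivative $X'$ is holomorphic near $[r_{+},\infty]$, and it equals $1+O(\delta)$. The equation becomes
\begin{equation}\label{odeX}
(X'^{-1}u')'+X'V_{*}(E-\mathcal{W})u=0 .
\end{equation}
We place the maximum of $\mathcal{W}$ at $z=0$. Then \eqref{odeX} holds in a fixed region $|\Im z|\leq c\langle\Re z\rangle$.

{\it Step 2}: we choose a contour. If $E\in\,]0,1]$, let $z_{1}\leq0\leq z_{2}$ be the real solutions of $\mathcal{W}=E$. Otherwise let $z_{1}=z_{2}=0$. The contour consists of $[z_{1},z_{2}]$ and the rays $z_{1}-\e^{\i\vartheta}\rr_{+}$ and $z_{2}+\e^{\i\vartheta}\rr_{+}$. We claim that, for a small fixed $\vartheta>0$ and all real $E>0$,
\begin{equation}\label{sector}
-\vartheta/2\leq\arg(E-\mathcal{W})\leq\pi/2\quad\text{on the two rays}.
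\end{equation}
It suffices to treat $E\leq1$. Let $l(x)=1+\max(x,0)$. Let $x+\i y$ lie on the ray from $z_{j}$ and let $s=|x-z_{j}|$, so that $|y|=s\tan\vartheta$. We have
\[
|\mathcal{W}^{(n)}(x+\i y')|\leq C_{n}\mathcal{W}(x)l^{-n}\ \text{ for }|y'|\leq|y|,\qquad|\mathcal{W}'(x)|\geq c\,\mathcal{W}(x)\,l^{-1}\min(1,|x|).
\]
Integrating the second bound gives $E-\mathcal{W}(x)\geq c\,\mathcal{W}(x)\min(1,s/l)^{2}$.

Suppose that $|y|\leq\delta_{0}l$, with $\delta_{0}$ small. Then Taylor's formula shows that $\Re(E-\mathcal{W})\geq0$, and that $\Im\mathcal{W}$ has the sign of $y\mathcal{W}'(x)$, which is negative. The case $|y|>\delta_{0}l$ occurs only on the left ray, with $s>\delta_{0}/\tan\vartheta$. There $|\mathcal{W}|\leq C\e^{-cs}E\leq\vartheta E/4$. This proves \eqref{sector}.

If $E$ is complex and $|E|\geq E_{0}$, then $\arg E=O(\delta)$ and $\Re(|E|-\mathcal{W})\geq|E|-1$. So \eqref{sector} holds up to $O(\delta)$.

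{\it Step 3}: suppose that $\cJ(\sigma)=0$. For $\delta\ll\vartheta$, the solution $u_{\infty}$ then decays exponentially at both ends of the contour $z(t)$. Multiplying \eqref{odeX} by $\bar u$ and integrating gives
\[
\int\Big((X'\dot z)^{-1}|\dot u|^{2}-X'\dot z\,V_{*}(E-\mathcal{W})|u|^{2}\Big)dt=0 .
\]
By \eqref{sector}, the arguments of both terms lie in $[-\pi+\vartheta/2,0]$, up to $O(\delta)$. This sector has opening less than $\pi$, so $u=0$, a contradiction.

{\it Step 4}: we prove the upper bound. We have $|z_{j}|\leq C(1+|\eta|^{-1})$, hence $|\sigma|\langle z_{j}\rangle\leq CZ$. On each ray the Volterra equation for the Jost solution has a kernel bounded by $C|\sigma|^{-1}|V_{*}\mathcal{W}|$. Since $|V_{*}|\mathcal{W}(z_{j})\leq|\sigma|^{2}$, the integral of this bound is at most $C|\sigma|\langle z_{j}\rangle$. So $|u|+|u'/\sigma|\leq\e^{CZ}$ at $z_{j}$.

Between $z_{j}$ and $0$ we apply Gronwall's inequality to $|u|+|V_{*}\mathcal{W}|^{-1/2}|X'^{-1}u'|$. Since $\mathcal{W}$ increases towards $0$, this quantity grows at most by the factor $\exp\big(C\int_{z_{1}}^{z_{2}}|V_{*}\mathcal{W}|^{1/2}dz\big)\leq\e^{CZ}$. We then evaluate the Wronskian at $z=0$.
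\end{proof}

\subsection{The Jost function for bounded frequencies}
\begin{lemma}\label{low}
Let $\sigma_{1},\lambda_{1}>0$. For $M$ in a complex neighborhood of $M_{0}$, one has $|\cJ(\pm\sigma)|\geq c$ for all $\sigma\in\,]0,\sigma_{1}]$ and $\lambda\in[0,\lambda_{1}]$.
\end{lemma}
\begin{proof}
Away from $\sigma=0$ this follows by continuity, since $|\cJ|\geq1$ at $M_{0}$.

Let $h$ be the solution of $h''+(1-\lambda z^{-2})h=0$ asymptotic to $\e^{\i z}$. By Nicholson's formula \cite[Ch.~9, Sect.~7]{Ol}, $|h|$ is non-increasing on $]0,\infty[$, so $|h|\geq1$. The quotient $u_{\infty}(x)/h(\sigma x)$ solves a Volterra equation on $[x_{1},\infty[$, with $x_{1}$ large and kernel
\[
\big(V(y)-\lambda y^{-2}\big)\int_{x}^{y}\frac{h(\sigma y)^{2}}{h(\sigma y')^{2}}dy'=O(y^{-2}\log y).
\]
By dominated convergence, $u_{\infty}/h(\sigma x_{1})$ and its derivative extend continuously in $(\sigma,\lambda,M)$ to $\sigma=0$. The limit is a non-zero solution with $R\to0$ at infinity.

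The solution $u_{-}$ also extends continuously to $\sigma=0$. At $M=M_{0}$ its limit corresponds to the solution of $\p_{r}\Delta\p_{r}R=\lambda R$ which is regular and positive at $r_{+}$. This solution is non-decreasing, so the two limits are linearly independent. Hence $|2\sigma\cJ(\sigma)|\geq c|h(\sigma x_{1})|\geq c$ for $\sigma$ small and $M$ close to $M_{0}$. The bound for $\cJ(-\sigma)$ follows by conjugation.
\end{proof}

\subsection{Continuation of the spheroidal eigenvalues}
For $\ell\geq1$ the function $\eta=\sigma\lambda_{\ell}(\sigma)^{-1/2}$ is strictly increasing in $\sigma$, because $\eta^{-2}$ is an eigenvalue of $-\sigma^{-2}\Delta_{\SS}+a^{2}\sin^{2}\theta$. For $0\leq\eta<a^{-1}$ we write $\lambda_{\ell}(\sigma)=\hat\lambda_{\ell}(\eta)$ and $w_{\ell}(\sigma)d\sigma=\hat w_{\ell}(\eta)d\eta$.

\begin{lemma}\label{angular}
Let $\eta_{2}<a^{-1}$. For large $\ell$, the functions $\hat\lambda_{\ell}$ and $\hat w_{\ell}$ extend holomorphically to a neighborhood of $[0,\eta_{2}]$ independent of $\ell$. There $\hat w_{\ell}$ is bounded by a power of $\ell$, and $\iota(\eta)^{2}\hat\lambda_{\ell}(\eta)=\ell(\ell+1)+O(1)$, where $\iota$ is holomorphic and is positive on $[0,\eta_{2}]$.
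\end{lemma}
\begin{proof}
The eigenvalue equation reads $-\Delta_{\SS}Y=\lambda\varpi Y$, with $\varpi=1-a^{2}\eta^{2}\sin^{2}\theta$. Differentiating the eigenvalue in $\eta$ gives
\[
\hat w_{\ell}=\hat\lambda_{\ell}^{1/2}\,Y(0)^{2}\Big/\int\varpi Y^{2}ds .
\]
Let $\iota=\pi^{-1}\int_{0}^{\pi}\varpi^{1/2}d\theta$ and $\vartheta=\iota^{-1}\int_{0}^{\theta}\varpi^{1/2}d\theta$, and define $e>0$ by $e^{2}\sin\vartheta=\varpi^{1/2}\sin\theta$. Then $e$ is analytic in $(\cos\vartheta,\eta)$. On the sphere with polar angle $\vartheta$, the function $\tilde Y=eY$ solves
\[
\big(-\Delta_{\SS}+e^{-1}(\Delta_{\SS}e)\big)\tilde Y=\iota^{2}\lambda\tilde Y .
\]
The potential is bounded and holomorphic for $\eta$ in a complex neighborhood of $[0,\eta_{2}]$. On axisymmetric functions the unperturbed eigenvalues $\ell(\ell+1)$ are simple, and their gaps tend to infinity. For large $\ell$, analytic perturbation theory therefore gives a holomorphic eigenvalue $\ell(\ell+1)+O(1)$ with a uniformly bounded Riesz projection. By elliptic regularity, the kernel of this projection is bounded by a power of $\ell$. Its value at the pole is $\tilde Y(0)^{2}/\int\tilde Y^{2}$, which equals $\iota\,e(0)^{2}\hat\lambda_{\ell}^{-1/2}\hat w_{\ell}$.
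\end{proof}

\end{document}
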